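\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F_2}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Inf}{\mathsf I}
\newcommand{\wh}{\widehat}
\newcommand{\Fold}{\mathcal F}
\DeclareMathOperator{\PDT}{PDT}
\DeclareMathOperator{\ML}{ML}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\fold}{fold}

\title{A subpolynomial bound for the log-rank conjecture\\ for XOR functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Boolean function on $\F^n$ with $k$ nonzero Fourier coefficients has a parity decision tree of depth $\exp(O((\log k)^{2/3}))$. Hence every XOR function of rank $k$ has deterministic communication complexity $k^{o(1)}$. The best previous bound, for both quantities, was $O(\sqrt k)$. The main step is a folding theorem: if the convolution square of a sparse signed measure on $\F^n$ nearly vanishes, then a quotient by a subspace of subpolynomial dimension merges a constant fraction of its mass.
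\end{abstract}

\section{Introduction}

Write $f:\F^n\to\{-1,1\}$ as $f=\sum_\alpha\wh f(\alpha)\chi_\alpha$, where $\chi_\alpha(x)=(-1)^{\alpha\cdot x}$. The \emph{sparsity} $k$ of $f$ is the number of nonzero coefficients. Its \emph{spectral norm} is $\|\wh f\|_1=\sum_\alpha|\wh f(\alpha)|\le\sqrt k$. Let $\PDT(f)$ be the least depth of a decision tree for $f$ whose nodes query parities $\chi_\alpha(x)$.

The log-rank conjecture of Lov\'asz and Saks~\cite{LS} asserts that the deterministic communication complexity of a Boolean matrix is polylogarithmic in its real rank. The \emph{XOR function} $F(x,y)=f(x+y)$ has rank exactly $k$~\cite{BC}. Its communication complexity is at most $2\PDT(f)$, and the two quantities are polynomially related~\cite{HHL}. So the log-rank conjecture for XOR functions is equivalent to the conjecture that $\PDT(f)\le(\log k)^{O(1)}$~\cite{MO,ZS}.

\paragraph{Previous results.}
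The best known upper bound in terms of $k$ is
\[
\PDT(f)=O(\sqrt k).
\]
It follows from the work of Tsang, Wong, Xie and Zhang~\cite{TWXZ} in 2013; see also Shpilka, Tal and Volk~\cite{STV}. It is still listed as the record in the November 2026 paper~\cite{Zha}. For general matrices, Lovett~\cite{Lov} and Sudakov and Tomon~\cite{ST} reached the same square-root bound. Better bounds are known for special classes. For example, Zhang~\cite{Zha} proved $\PDT(f)=O(4^d\log\|\wh f\|_1)$ when $f$ has $\F$-degree $d\ge2$. In the other direction, $\PDT(f)$ can be $\Omega((\log k)^{\log_36})$~\cite{OSTWZ}.

Mande and Sanyal~\cite{MS} reproved the $O(\sqrt k)$ bound by sampling random elements of the Fourier support. They conjectured a ``folding'' property of the support that would give $k^{1/4+o(1)}$. Hatami, Hosseini, Lovett and Ostuni~\cite{HHLO} refuted that conjecture. They also constructed functions for which no single parity query merges more than $O(k^{5/6})$ Fourier coefficients, and Tarannikov~\cite{Tar} lowered this to $O(\sqrt k)$.

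\paragraph{New results.}
We replace the square root by a subpolynomial function, with no assumption on $f$.

\begin{theorem}\label{thm:main}
Every $f:\F^n\to\{-1,1\}$ of sparsity $k\ge2$ satisfies
\[
\PDT(f)\le\exp\bigl(O((\log k)^{2/3})\bigr).
\]
Consequently, every XOR function of rank $k\ge 2$ has deterministic communication complexity at most $\exp(O((\log k)^{2/3}))=k^{o(1)}$.
\end{theorem}

This does not reach the conjectured polylogarithmic bound, and it does not apply to general matrices.

The proof folds the spectrum along a whole subspace at once. Let $\sigma:\F^n\to\R$ have support $S$ and $\|\sigma\|_1=1$, so that $\mu=|\sigma|$ is a probability distribution. Let $V$ be a subspace. In each coset of $V$ that meets $S$, select one element of largest $\mu$-mass, breaking ties by a fixed order. Let $\Fold(V)$ be the set of elements of $S$ that are not selected, and put
\[
\fold(V)=\mu(\Fold(V))=1-\sum_{c\in\F^n/V}\ \max_{\alpha\in c}\mu(\alpha).
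\]
Convolution is unnormalized: $(\sigma*\sigma)(\gamma)=\sum_\alpha\sigma(\alpha)\sigma(\alpha+\gamma)$.

\begin{theorem}[Folding theorem]\label{thm:fold}
There are absolute constants $C,D_0$ such that the following holds for every integer $D\ge D_0$. Suppose that $\sigma:\F^n\to\R$ has at most $e^{D^3}$ nonzero entries, and that
\[
\|\sigma\|_1=1,\qquad\|\sigma*\sigma\|_1\le e^{-CD^2}.
\]
Then some subspace $V$ of dimension at most $e^{CD^2}$ has $\fold(V)\ge1/5$.
\end{theorem}

The proof works with $C=2\cdot10^5$; constants are not optimized. The theorem applies to Boolean functions because $f^2=1$ says that $\wh f*\wh f$ is the unit mass at $0$.

\paragraph{Outline.}
The square of a real polynomial of degree $O(D)$ cannot nearly vanish: in coefficient $\ell_1$ norm, $\|p^2\|_1\ge e^{-O(D^2)}\|p\|_1^2$ for multilinear $p$, whatever the number of variables (Section~\ref{sec:poly}). We show that a counterexample to Theorem~\ref{thm:fold} would produce a polynomial violating this inequality.

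Draw $X_1,\dots,X_t$ independently from $\mu$, where $t=e^{\Theta(D^2)}$. Let $\nu$ be the law of $X_1$ conditioned on the sum $X_1+\dots+X_t$, and give $\nu$ the signs of $\sigma$. This new signed measure still has a nearly vanishing square (Section~\ref{sec:entropy}).

It also has low degree in suitable coordinates (Section~\ref{sec:structure}). Modulo a subspace $V$ of dimension $t^{O(1)}$, there are independent subspaces $W_1,\dots,W_t$, with $W_i$ attached to $X_i$, such that a typical sample from $\nu$ has nonzero components in at most $D$ of them. This holds for \emph{every} distribution on at most $e^{D^3}$ points.

Finally we treat the components as formal variables (Section~\ref{sec:proof}). If no small subspace folds $\sigma$, then little mass cancels in the quotient, and we obtain the forbidden polynomial.

\paragraph{Sources of ideas.}
The reduction in Section~\ref{sec:reduction} follows~\cite{STV,TWXZ}. Building subspaces from random elements of the support is in the spirit of~\cite{MS}. Dimension-free product inequalities are due to Enflo~\cite{Enf} and to Beauzamy, Bombieri, Enflo and Montgomery~\cite{BBEM}; we prove the quantitative version that we need. Its proof removes influential variables, a standard device (see~\cite{MNV}). Lemma~\ref{lem:square} uses the pigeonhole argument of correlation rounding~\cite{RT}. Lemma~\ref{lem:dim} is an entropy form of the principle that large additive energy forces low dimension~\cite{SY,Blo}.

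The paper is self-contained apart from Khintchine's inequality and basic information theory. Logarithms are natural. We write $\Ent$ for entropy and $\Inf$ for mutual information.

\section{From folding to parity decision trees}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:fold}]
Put $D=\max\{D_0,\lceil(\log k)^{1/3}\rceil\}$ and $T=e^{CD^2}$. For a subspace $V$ and a point $x$, the function $h\mapsto f(x+h)$ on $V^\perp$ has one Fourier coefficient for each coset $c$ of $V$, namely
\begin{equation}\label{eq:restrict}
f_c(x)=\sum_{\alpha\in c}\wh f(\alpha)\chi_\alpha(x).
\end{equation}
So restriction to an affine subspace increases neither sparsity nor spectral norm. We first find an affine subspace of codimension $O(T\log k)$ on which $f$ is constant. Write $A=\|\wh f\|_1$.

\emph{Large norm.} Suppose $A^2\ge T$. Then $\sigma=\wh f/A$ has $\|\sigma*\sigma\|_1=A^{-2}\le1/T$. Let $V$ be given by Theorem~\ref{thm:fold}. Let $s_c$ and $m_c$ be the sum and the maximum of $|\wh f|$ on the coset $c$. For uniformly random $x$, Parseval's identity gives
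\[
\E|f_c(x)|\le\Bigl(\sum_{\alpha\in c}\wh f(\alpha)^2\Bigr)^{1/2}\le\sqrt{s_cm_c}\le\frac{s_c+m_c}{2}.
\]
Summing over $c$, some restriction of codimension at most $T$ has spectral norm at most $A(1-\fold(V)/2)\le0.9A$. Since $A\le\sqrt k$, after $O(\log k)$ such restrictions we have $A^2<T$.

\emph{Small norm.} Suppose $f$ has at least two nonzero coefficients. Let the two largest magnitudes be $a=|\wh f(\alpha)|\ge b=|\wh f(\beta)|$, and put $\gamma=\alpha+\beta$. Parseval's identity gives $a\ge1/A$.

Since $f^2=1$, the products $\wh f(y)\wh f(y+\gamma)$ sum to zero over the unordered pairs $\{y,y+\gamma\}$. So the pairs whose product has sign opposite to $\wh f(\alpha)\wh f(\beta)$ have total absolute product at least $ab$. All entries of these pairs have magnitude at most $b$. Hence the magnitudes of their smaller entries sum to at least $a$.

Fix $\chi_\gamma(x)=\sgn(\wh f(\alpha)\wh f(\beta))$. By~\eqref{eq:restrict}, the spectral norm drops by at least $2a\ge2/A$. After at most $T/2$ such steps a single coefficient remains, and one more constraint makes $f$ constant.

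\emph{Building the tree.} We have shown that the original $f$ is constant on some $x+V^\perp$ with $\dim V=O(T\log k)$. Then $f_c(x)=0$ for each coset $c\ne V$. So each such coset that meets the Fourier support contains at least two of its elements, and at most $(k+1)/2$ cosets meet the support.

Query a basis of $V$. By~\eqref{eq:restrict}, every resulting restriction has sparsity at most $(k+1)/2$. After $O(\log k)$ rounds the sparsity is $1$, and one more query suffices. The total depth is $O(T\log^2k)=\exp(O((\log k)^{2/3}))$. Two players holding $x$ and $y$ can evaluate a parity of $x+y$ with two bits, which gives the communication bound.
\end{proof}

\section{Squares of polynomials}\label{sec:poly}

In this section polynomials have real coefficients and formal commuting variables. The norms $\|p\|_1$ and $\|p\|_2$ are those of the coefficient vector. We write $p_{\le r}$ for the part of $p$ of degree at most $r$. We write $\ML(p)$ for the result of deleting all monomials divisible by the square of a variable. Note that $\ML(p^2)=\ML(\ML(p)^2)$.

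\begin{lemma}\label{lem:disjoint}
Let $P$ be multilinear of degree at most $r$, where $r\ge1$. Suppose $P$ has $u$ monomials on pairwise disjoint sets of variables, each with coefficient of magnitude at least $b>0$. If $u>1+4r4^r\log(\|P\|_2/b)$, then $\|\ML(P^2)\|_2\ge b^2/2$.
\end{lemma}

\begin{proof}
Put $\tau=1/(2r4^r)$. As long as the current polynomial $Q=\sum_IQ_Iy^I$ has a variable $y_i$ with $\sum_{I\ni i}Q_I^2>\tau\|Q\|_2^2$, set that variable to zero. Start from $Q=P$. After $j\le u-1$ steps one of the $u$ monomials survives, so
\[
b^2\le\|Q\|_2^2\le e^{-\tau j}\|P\|_2^2.
\]
By the hypothesis on $u$, this is impossible for $j=u-1$. So the process stops at some $Q$ with $\|Q\|_2\ge b$ and $\sum_{I\ni i}Q_I^2\le\tau\|Q\|_2^2$ for all $i$.

Evaluate $Q$ at independent uniform points of the complex unit circle. Then
\[
\|Q^2\|_2^2=\E|Q|^4\ge(\E|Q|^2)^2=\|Q\|_2^4.
\]
Each monomial of $Q^2$ arises from at most $4^r$ ordered pairs $(I,I')$. It fails to be multilinear exactly when $I\cap I'\ne\emptyset$. By Cauchy--Schwarz,
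\[
\|Q^2-\ML(Q^2)\|_2^2\le4^r\sum_{I\cap I'\ne\emptyset}Q_I^2Q_{I'}^2\le4^rr\tau\|Q\|_2^4=\tfrac12\|Q\|_2^4.
\]
Hence $\|\ML(Q^2)\|_2^2\ge b^4/2$. Finally, $\ML(Q^2)$ is obtained from $\ML(P^2)$ by setting variables to zero.
\end{proof}

\begin{proposition}\label{prop:enflo}
If $p$ is multilinear of degree at most $r$, where $r\ge1$, then $\|p^2\|_1\ge e^{-20r^2}\|p\|_1^2$.
\end{proposition}

\begin{proof}
Assume $\|p\|_1=1$ and put $b=1/(r+1)$. Some homogeneous part $p_d$ has $\|p_d\|_1\ge b$. If $d=0$, the constant term of $p^2$ is at least $b^2$ and we are done. So assume $d\ge1$.

Let $u=2^{10r}$, so that $ur\le e^{8r}$. Draw $u$ independent monomials of $p_d$, each with probability proportional to the magnitude of its coefficient. Write the $a$-th one as $x_{v(a,1)}\cdots x_{v(a,d)}$ with increasing indices. Let $z(a,j)$ be the reciprocal of the conditional probability of the observed value $v(a,j)$, given $v(a,1),\dots,v(a,j-1)$. Take new variables $y_{a,j}$, and let $\varphi$ be the substitution
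\[
x_v\longmapsto\sum_{(a,j):\,v(a,j)=v}z(a,j)\,y_{a,j}.
\]
Put $P=\ML(\varphi(p))$. The product $\prod_jz(a,j)$ is the reciprocal of the probability of the $a$-th monomial. So for every $a$, the coefficient of $y_{a,1}\cdots y_{a,d}$ in $P$ is $\pm\|p_d\|_1$.

We claim that every polynomial $q$ of degree at most $\ell$ satisfies
\begin{equation}\label{eq:subst}
\E\|\ML(\varphi(q))\|_1\le(ur)^\ell\|q\|_1.
\end{equation}
It suffices to treat $q=x_{w_1}\cdots x_{w_\ell}$, with repetitions allowed. In this case
\[
\|\ML(\varphi(q))\|_1\le\sum_\iota\prod_{l=1}^\ell\mathbf1[v(\iota(l))=w_l]\;z(\iota(l)),
\]
where $\iota$ ranges over the injections $[\ell]\to[u]\times[d]$. Reveal the values $v(a,j)$ in lexicographic order. Each position $(a,j)$ carries at most one factor of the product. By the definition of $z$, that factor has conditional expectation at most $1$ given the earlier positions. So each product has expectation at most $1$, which proves~\eqref{eq:subst}.

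Apply~\eqref{eq:subst} to $p$ and to $p^2$. By Markov's inequality, some outcome satisfies both
\[
\|P\|_1\le3e^{8r^2}\qquad\text{and}\qquad\|\ML(P^2)\|_1=\|\ML(\varphi(p^2))\|_1\le3e^{16r^2}\|p^2\|_1.
\]
Then $\log(\|P\|_2/b)\le10r^2$. Since $u>1+40r^34^r$, Lemma~\ref{lem:disjoint} gives $\|\ML(P^2)\|_1\ge b^2/2$. Thus $\|p^2\|_1\ge e^{-16r^2}/(6(r+1)^2)\ge e^{-20r^2}$.
\end{proof}

\begin{corollary}\label{cor:low}
Let $D\ge1$ be an integer, and let $p$ be multilinear of degree at most $3D$. If $\|p\|_1\le1$ and $\|p_{\le D}\|_1\ge1/4$, then $\|(p^2)_{\le3D}\|_1\ge e^{-600D^2}$.
\end{corollary}

\begin{proof}
Put $\theta=e^{-200D}$ and $\tilde p(x)=p(\theta x)$. Then $\|\tilde p\|_1\ge\theta^D/4$ and $\|\tilde p^{\,2}\|_1\le\|(p^2)_{\le3D}\|_1+\theta^{3D}$. Proposition~\ref{prop:enflo} gives
\[
\|(p^2)_{\le3D}\|_1\ge\tfrac1{16}e^{-180D^2}\theta^{2D}-\theta^{3D}=\tfrac1{16}e^{-580D^2}-e^{-600D^2}\ge e^{-600D^2}.\qedhere
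\]
\end{proof}

\section{Conditioning on a sum}\label{sec:entropy}

From now on $D$ is a large integer, and $\sigma:\F^n\to\R$ has $\|\sigma\|_1=1$ and support $S$ of size $k\le e^{D^3}$. Put
\[
\mu=|\sigma|,\qquad B=\lceil e^{2000D^2}\rceil.
\]
The notation $o(1)$ means a quantity that tends to $0$ as $D\to\infty$, uniformly in $n$ and $\sigma$.

Let $X_1,X_2,\dots$ be independent with law $\mu$, and let $Z_m=X_1+\dots+X_m$. For $z$ in the support of $Z_m$, let $\mu_{m,z}$ be the law of $X_1$ given $Z_m=z$. Put
\[
a_m=\Ent(X_1\mid Z_m)\in[0,D^3].
\]
Revealing one summand leaves a sum of $m-1$ independent samples, so $\Ent(X_1\mid X_2,Z_m)=a_{m-1}$. This and the chain rule give
\begin{equation}\label{eq:entropy}
\Inf(X_1;X_2\mid Z_m)=a_m-a_{m-1},\qquad\Ent(X_1,\dots,X_m\mid Z_m)=a_1+\dots+a_m.
\end{equation}
In particular, $a_m$ is nondecreasing.

\begin{lemma}[The square stays small]\label{lem:square}
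There is an integer $t\in(B,2B]$ such that the signed measures $\sigma_z=\sgn(\sigma)\,\mu_{t,z}$ satisfy
\[
\E\|\sigma_{Z_t}*\sigma_{Z_t}\|_1\le\|\sigma*\sigma\|_1+\sqrt{2D^3/B}.
\]
\end{lemma}

\begin{proof}
Choose $t\in(B,2B]$ with $a_t-a_{t-1}\le D^3/B$. Let $\pi_m$ be the law of $Z_m$. The law of $(X_1,X_2)$ given $Z_t=z$ is
\[
\mu^{(2)}_z(\alpha,\beta)=\mu(\alpha)\mu(\beta)\,\frac{\pi_{t-2}(z+\alpha+\beta)}{\pi_t(z)}.
\]
By~\eqref{eq:entropy}, Pinsker's inequality and Jensen's inequality,
\[
\E\bigl\|\mu^{(2)}_{Z_t}-\mu_{t,Z_t}\otimes\mu_{t,Z_t}\bigr\|_1\le\sqrt{2D^3/B}.
\]
So, up to this expected error in $\ell_1$ norm, we may replace $\sigma_z*\sigma_z$ by the function
\[
\gamma\longmapsto\sum_{\alpha+\beta=\gamma}\sgn(\sigma(\alpha)\sigma(\beta))\,\mu^{(2)}_z(\alpha,\beta)=(\sigma*\sigma)(\gamma)\,\frac{\pi_{t-2}(z+\gamma)}{\pi_t(z)}.
\]
Averaged over $z\sim\pi_t$, the $\ell_1$ norm of this function is at most $\|\sigma*\sigma\|_1$.
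\end{proof}

The next lemma says that a sum of $R$ samples nearly determines a subspace, of dimension not much larger than $R$, that contains most of the summands.

\begin{lemma}[Low dimension]\label{lem:dim}
There are an integer $R\in(B^{10},B^{20}]$ and subspaces $U_z$ of dimension less than $RB$ such that $\Pr[X_1\in U_{Z_R}]=1-o(1)$.
\end{lemma}

\begin{proof}
Let $\bar a_m=(a_1+\dots+a_m)/m$. Then $\bar a_m-\bar a_{m-1}=(a_m-\bar a_m)/(m-1)$. Summed over $B^{10}<m\le B^{20}$, the left side is at most $D^3$. The sum of $1/(m-1)$ over this range is at least $\log B^{10}\ge D^2$. So some $R$ in the range satisfies
\begin{equation}\label{eq:slope}
a_R-\bar a_R\le D.
\end{equation}

Put $N=RB$ and $\theta=\sqrt B$. Fix $z$ and let $\nu=\mu_{R,z}$. As long as the support of what remains of $\nu$ contains $N$ linearly independent vectors, subtract the largest multiple of the uniform distribution on those vectors that keeps the remainder nonnegative. Each step shrinks the support. We end with $\nu=\nu_0+\nu_1$, where
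\begin{itemize}
\item $\nu_0\ge0$ is supported on a subspace $U_z$ of dimension less than $N$;
\item $\nu_1$ is a nonnegative combination of uniform distributions on linearly independent sets of size $N$. Call its total mass $\delta_z$.
\end{itemize}

For $w:\F^n\to\R$ write $\check w(x)=\sum_yw(y)\chi_y(x)$, and take $L^R$ norms with respect to uniform $x$. Linearly independent vectors give independent uniform signs $\chi_y(x)$. By Khintchine's inequality, a sum of $N$ such signs has $L^R$ norm at most $\sqrt{RN}$. Hence $\|\check\nu_1\|_{L^R}\le\sqrt{R/N}=1/\theta$. Also $|\check\nu_0|\le1$. So $w=\nu_0+\theta\nu_1$ satisfies
\[
\sum_{y_1+\dots+y_R=z}w(y_1)\cdots w(y_R)=\E_x\bigl[\chi_z(x)\check w(x)^R\bigr]\le2^R.
\]

Gibbs' inequality says that $\Ent(\pi)+\E_\pi\log g\le\log\sum g$ for a distribution $\pi$ and a nonnegative function $g$ that is positive on the support of $\pi$. Apply it on the set of tuples with sum $z$, with $g=\prod_iw(y_i)$ and with $\pi$ the law of $(X_1,\dots,X_R)$ given $Z_R=z$. All marginals of $\pi$ equal $\nu$, so
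\[
\Ent(X_1,\dots,X_R\mid Z_R=z)+R\sum_y\nu(y)\log w(y)\le R\log2.
\]
For $y$ in the support of $\nu$, put $\lambda=\nu_1(y)/\nu(y)$. By concavity,
\[
\log w(y)=\log\nu(y)+\log(1-\lambda+\lambda\theta)\ge\log\nu(y)+\lambda\log\theta.
\]
Thus $\sum_y\nu(y)\log w(y)\ge-\Ent(\nu)+\delta_z\log\theta$. Average over $z$ and use~\eqref{eq:entropy} to get
\[
\bar a_R-a_R+(\E\,\delta_{Z_R})\log\theta\le\log2.
\]
By~\eqref{eq:slope},
\[
\Pr[X_1\notin U_{Z_R}]\le\E\,\delta_{Z_R}\le\frac{D+\log2}{1000D^2}=o(1).\qedhere
\]
\end{proof}

\section{Low-degree coordinates}\label{sec:structure}

Fix $t$ as in Lemma~\ref{lem:square}. For subspaces $W_i$ we write $W_I=\sum_{i\in I}W_i$. We call subspaces \emph{independent modulo $V$} if their images in $\F^n/V$ form a direct sum. Some of the images may be zero.

\begin{proposition}\label{prop:structure}
There are a random variable $\Omega$, independent of $(X_1,\dots,X_t)$, and subspaces
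\[
V=V(\Omega),\qquad W_i=W_i(\Omega,X_i)\quad(i\in[t]),
\]
each of dimension at most $B^{50}$, with the following properties.
\begin{enumerate}
\item[(a)] With probability $1-o(1)$, the subspaces $W_1,\dots,W_t$ are independent modulo $V$.
\item[(b)] Given $(\Omega,X_1,\dots,X_t)$, draw $Y$ from $\mu_{t,Z_t}$. With probability $1-o(1)$, we have $Y\in V+W_I$ for some $I\subseteq[t]$ with $|I|\le D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $R$ and $U_z$ from Lemma~\ref{lem:dim}, and put $M=RB^2\le B^{22}$. For a $t$-subset $J\subseteq[R]$, put $Z_J=\sum_{j\in J}X_j$. A \emph{$J$-sample} is a fresh draw from $\mu_{t,Z_J}$.

\medskip\noindent\emph{Step 1: a sample is spanned by samples that barely overlap it.}
Given $X_1,\dots,X_R$, draw independent pairs $(J_m,Y_m)$ for $0\le m\le M$. Here $J_m$ is a uniform $t$-subset of $[R]$ and $Y_m$ is a $J_m$-sample.

For fixed $J$, a $J$-sample and $Z_J$ have the same joint law as $(X_1,Z_t)$, and they are independent of the $X_j$ with $j\notin J$. So $(Y_0,Z_R)$ has the same law as $(X_1,Z_R)$. Hence $Y_0\in U_{Z_R}$ with probability $1-o(1)$.

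Consider those $Y_m$ that lie in $U_{Z_R}$ but not in the span of the other $M$ samples. They are linearly independent, so there are fewer than $RB$ of them. By exchangeability, $Y_0$ is one of them with probability at most $RB/(M+1)\le1/B$.

The probability that $|J_m\cap J_0|\ge2$ for some $m\ge1$ is at most $Mt^4/R^2\le16B^6/R=o(1)$. So with probability $1-o(1)$,
\begin{equation}\label{eq:span}
Y_0\in\spn\{Y_m:\ m\ge1,\ |J_m\cap J_0|\le1\}.
\end{equation}
By symmetry, this also holds conditioned on $J_0=[t]$.

\medskip\noindent\emph{Step 2: one subspace for each summand.}
Let $\omega=(X_{t+1},\dots,X_R)$. Given $X_1,\dots,X_R$, generate $t+1$ independent lists, each of $M$ independent samples:
\begin{itemize}
\item Each entry of list $0$ is a $J$-sample, for a fresh uniform $t$-subset $J$ of $[R]\setminus[t]$.
\item For $i\in[t]$, each entry of list $i$ is a $(\{i\}\cup J')$-sample, for a fresh uniform $(t-1)$-subset $J'$ of $[R]\setminus[t]$.
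\end{itemize}
Let $V_0$ be the span of list $0$, and let $W_i$ be the span of list $i$.

We can realize the experiment of Step 1, with $J_0=[t]$, as follows. For each $m\ge1$, first draw $J_m\cap[t]$. If it is $\emptyset$ or $\{i\}$, take $Y_m$ to be the next unused entry of list $0$ or list $i$, respectively. Otherwise generate $Y_m$ separately. Put $Y=Y_0$. Then~\eqref{eq:span} gives
\begin{equation}\label{eq:linear}
\Pr[Y\in V_0+W_{[t]}]=1-o(1).
\end{equation}

We may write $W_i=W(\omega,X_i,\xi_i)$ for a fixed function $W$ and independent, identically distributed random seeds $\xi_i$. By a \emph{block} we mean a subspace $W(\omega,X',\xi')$, with the same $\omega$ but with a fresh sample $X'\sim\mu$ and a fresh seed $\xi'$. Given $(\omega,V_0)$, the subspaces $W_1,\dots,W_t$ are independent blocks. Every block has dimension at most $M$.

\medskip\noindent\emph{Step 3: general position.}
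Take further independent blocks $W'_1,W'_2,\dots$, and put
\[
V_j=V_0+W'_1+\dots+W'_j,\qquad\phi_j=\E[\dim V_{j+1}-\dim V_j]\in[0,M].
\]
Thus $\phi_j$ is the expected dimension of a fresh block modulo $V_j$, so it is nonincreasing in $j$.

Put $s=t^2$. Among the $sMB$ indices $j=0,s,2s,\dots,(sMB-1)s$, some $j$ has $\phi_j-\phi_{j+s}\le1/(sB)$. Fix this $j$ and set
\[
V=V_j,\qquad\Omega=(\omega,V,\xi_1,\dots,\xi_t).
\]
Then $\Omega$ is independent of $(X_1,\dots,X_t)$, and $\dim V\le M(1+s^2MB)\le B^{50}$.

For the analysis only, extend $W_1,\dots,W_t$ by fresh blocks to $W_1,\dots,W_s$. The nonnegative integer
\[
\sum_{i=1}^s\dim\frac{W_i+V}{V}-\dim\frac{W_{[s]}+V}{V}
\]
has expectation $\sum_{l=0}^{s-1}(\phi_j-\phi_{j+l})\le1/B$. Let $\mathcal G$ be the event that this integer is zero, that is, that $W_1,\dots,W_s$ are independent modulo $V$. Then $\Pr[\mathcal G]\ge1-1/B$, which proves (a).

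\medskip\noindent\emph{Step 4: the degree bound.}
On $\mathcal G$, each $y\in V+W_{[s]}$ has a unique minimal set $I_y\subseteq[s]$ with $y\in V+W_{I_y}$. Fix $y\in S$. Given $V$, the blocks $W_1,\dots,W_s$ are exchangeable, and $\mathcal G$ is invariant under permuting them. So, given that $\mathcal G$ holds and that $I_y$ exists and has size $d$, the set $I_y$ is a uniform $d$-subset of $[s]$. It lies in $[t]$ with probability at most $(t/s)^d=t^{-d}$. Therefore
\[
\Pr\bigl[\mathcal G\text{ holds, and some }y\in S\cap(V+W_{[t]})\text{ has }|I_y|>D\bigr]\le k\,t^{-D}=o(1).
\]
Since $Y\in S$ and $V_0\subseteq V$, this and~\eqref{eq:linear} prove (b).
\end{proof}

\section{Proof of the folding theorem}\label{sec:proof}

Let $C=2\cdot10^5$, so that $B^{51}\le e^{CD^2}$. Assume that $\|\sigma*\sigma\|_1\le e^{-CD^2}$. Suppose, for a contradiction, that
\begin{equation}\label{eq:nofold}
\fold(L)<1/5\quad\text{for every subspace $L$ with }\dim L\le B^{51}.
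\end{equation}
Take $\Omega,V,W_1,\dots,W_t$ from Proposition~\ref{prop:structure}, and put
\[
\nu=\mu_{t,Z_t},\qquad\rho=\sgn(\sigma)\,\nu,\qquad r=3D,\qquad\Lambda=8r+1,\qquad\eta=e^{-700D^2}.
\]

\paragraph{Step 1: enlarging $V$.}
Two things could prevent us from reading $\rho*\rho$ as the square of a polynomial. Some $W_i$ might be used by many samples, or two long vectors might often have a short sum. We remove both obstacles by enlarging $V$.

For a subspace $L\supseteq V$, define the \emph{length}
\[
|y|_L=\min\{|I|:\ I\subseteq[t],\ y\in L+W_I\},
\]
with $|y|_L=\infty$ if no such $I$ exists. Length satisfies the triangle inequality. It depends only on the coset $y+L$, and it does not increase when $L$ grows.

For $K\subseteq[t]$ and $Q\subseteq S$, let $L(K,Q)=V+W_K+\spn Q$. Choose $(K,Q)$ to maximize
\begin{equation}\label{eq:objective}
\sum_y\nu(y)\max\bigl\{0,\ 2r-|y|_{L(K,Q)}\bigr\}-\eta\bigl(|K|+\Lambda|Q|\bigr),
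\end{equation}
breaking ties by a fixed order. Put $L=L(K,Q)$. The sum in~\eqref{eq:objective} lies in $[0,2r]$, so comparison with $K=Q=\emptyset$ gives
\begin{equation}\label{eq:cost}
|K|+\Lambda|Q|\le2r/\eta.
\end{equation}
In particular, $\dim L\le B^{50}(1+2r/\eta)\le B^{51}$.

\paragraph{Step 2: $L$ does not fold $\nu$ much.}
The subspace $L$ is determined by $\Omega$ together with
\[
\Theta=\bigl(\{(i,X_i):i\in K\},\ Q\bigr).
\]
By~\eqref{eq:cost}, $\Theta$ consists of at most $2r/\eta$ items from a fixed set of size $(t+1)k$. Hence
\[
\Ent(\Theta)\le(2r/\eta)\log\bigl((t+1)k+1\bigr)=o(t).
\]

Given $(\Omega,X_1,\dots,X_t)$, draw a fresh tuple $(Y_1,\dots,Y_t)$ from the conditional law of $t$ independent $\mu$-samples given that their sum is $Z_t$. Unconditionally, the $Y_i$ are independent with law $\mu$, and they are jointly independent of $\Omega$. Conditionally on $(\Omega,X_1,\dots,X_t)$, each $Y_i$ has law $\nu$. Therefore
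\[
t\,\Inf(Y_1;\Omega,\Theta)=\sum_{i=1}^t\Inf(Y_i;\Omega,\Theta)\le\Inf(Y_1,\dots,Y_t;\Omega,\Theta)\le\Ent(\Theta).
\]
So $\Inf(Y_1;L)=o(1)$. By Pinsker's inequality and~\eqref{eq:nofold},
\begin{equation}\label{eq:transfer}
\E\,\nu(\Fold(L))=\Pr[Y_1\in\Fold(L)]\le\E\,\mu(\Fold(L))+o(1)\le\tfrac15+o(1).
\end{equation}

\paragraph{Step 3: fixing an outcome.}
Consider the following four events:
\begin{enumerate}
\item[(i)] $W_1,\dots,W_t$ are independent modulo $V$;
\item[(ii)] $\nu\{y:|y|_L\le D\}\ge3/4$;
\item[(iii)] $\|\rho*\rho\|_1\le e^{-800D^2}$;
\item[(iv)] $\nu(\Fold(L))\le1/4$.
\end{enumerate}
By Proposition~\ref{prop:structure} and Markov's inequality, (i) and (ii) fail with probability $o(1)$. Lemma~\ref{lem:square} gives $\E\|\rho*\rho\|_1\le e^{-900D^2}$, so (iii) fails with probability $o(1)$. By~\eqref{eq:transfer}, (iv) fails with probability at most $4/5+o(1)$. Fix an outcome in which all four hold. From now on, write $|y|$ for $|y|_L$.

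\paragraph{Step 4: short vectors are monomials.}
Let $\overline W_i=(W_i+V)/V$. We claim that
\begin{equation}\label{eq:local}
I\subseteq[t]\setminus K,\quad|I|\le8r,\quad w_i\in\overline W_i,\quad\sum_{i\in I}w_i\in L/V\qquad\Longrightarrow\qquad\text{all }w_i=0.
\end{equation}
Indeed, write $\sum_{i\in I}w_i\equiv w+\sum_{g\in Q'}g\pmod V$, with $w\in W_K$ and $Q'\subseteq Q$. If $Q'$ is empty, then (i) gives the claim. Otherwise pick $g\in Q'$. The subspace $L(K\cup I,Q\setminus\{g\})$ contains $g$, so it contains $L$. Its penalty in~\eqref{eq:objective} is strictly smaller, since $|I|<\Lambda$. This contradicts maximality.

By~\eqref{eq:local}, each $y$ with $|y|\le4r$ has exactly one expression
\[
y\equiv\sum_{i\in I(y)}w_i\pmod L
\]
with $I(y)\subseteq[t]\setminus K$, $|I(y)|\le4r$ and $0\ne w_i\in\overline W_i$. A shortest expression has this form, so $|I(y)|=|y|$. Introduce a formal variable $x_{i,w}$ for each $i\notin K$ and each nonzero $w\in\overline W_i$. Define
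\[
m(y)=\prod_{i\in I(y)}x_{i,w_i}.
\]
This is a multilinear monomial of degree $|y|$, and $m(y)=m(y')$ if and only if $y\equiv y'\pmod L$. Uniqueness also shows that if $|y|,|y'|\le2r$ and $I(y)\cap I(y')=\emptyset$, then
\begin{equation}\label{eq:mult}
|y+y'|=|y|+|y'|\qquad\text{and}\qquad m(y+y')=m(y)m(y').
\end{equation}

\paragraph{Step 5: few pairs are bad.}
Maximality of~\eqref{eq:objective} has two more consequences. First, for each $i\notin K$,
\begin{equation}\label{eq:popular}
\nu\{y:\ |y|\le2r,\ i\in I(y)\}\le\eta.
\end{equation}
Indeed, adding $i$ to $K$ costs $\eta$ and shortens every such $y$ by at least $1$. Second, for each $g\in S$ with $|g|>2r$,
\begin{equation}\label{eq:far}
\nu\{y:\ |y+g|\le r\}\le\Lambda\eta.
\end{equation}
Indeed, every such $y$ has $|y|\ge r+1$ by the triangle inequality. Adding $g$ to $Q$ costs $\Lambda\eta$ and reduces the length of every such $y$ to at most $r$.

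Call a pair $(y,y')\in S^2$ \emph{bad} if one of the following holds:
\begin{itemize}
\item $|y|,|y'|\le2r$ and $I(y)\cap I(y')\ne\emptyset$;
\item $\max\{|y|,|y'|\}>2r$ and $|y+y'|\le r$.
\end{itemize}
By~\eqref{eq:popular} and~\eqref{eq:far}, the bad pairs have $\nu\otimes\nu$-measure at most $(2r+2\Lambda)\eta$. For a pair that is not bad,~\eqref{eq:mult} shows that $|y+y'|\le r$ if and only if $|y|+|y'|\le r$. In that case $m(y+y')=m(y)m(y')$.

\paragraph{Step 6: the contradiction.}
Define the polynomials
\[
p=\sum_{|y|\le r}\rho(y)\,m(y),\qquad q=\sum_{|\gamma|\le r}(\rho*\rho)(\gamma)\,m(\gamma).
\]
Then $p$ is multilinear, has degree at most $r=3D$, and satisfies $\|p\|_1\le1$. Expanding,
\[
(p^2)_{\le r}=\sum_{|y|+|y'|\le r}\rho(y)\rho(y')\,m(y)m(y'),\qquad q=\sum_{|y+y'|\le r}\rho(y)\rho(y')\,m(y+y').
\]
Every pair that is not bad contributes equally to the two sums. Also $\|q\|_1\le\|\rho*\rho\|_1$. So (iii) gives, for large $D$,
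\begin{equation}\label{eq:upper}
\|(p^2)_{\le3D}\|_1\le e^{-800D^2}+2(2r+2\Lambda)\eta<e^{-600D^2}.
\end{equation}

On the other hand, the coefficients of $p_{\le D}$ are the sums $\sum_{y\in c}\rho(y)$ over the cosets $c$ of $L$ of length at most $D$. Each coset contains at most one element of $S\setminus\Fold(L)$, so
\[
\Bigl|\sum_{y\in c}\rho(y)\Bigr|\ge\nu(c)-2\nu(c\cap\Fold(L)).
\]
By (ii) and (iv), $\|p_{\le D}\|_1\ge\frac34-2\cdot\frac14=\frac14$. Corollary~\ref{cor:low} now gives $\|(p^2)_{\le3D}\|_1\ge e^{-600D^2}$, contradicting~\eqref{eq:upper}.

This proves Theorem~\ref{thm:fold}, and hence Theorem~\ref{thm:main}.\qed

\paragraph{Remark on the exponent.}
With subspaces of dimension $B^{O(1)}$, Proposition~\ref{prop:structure} gives degree $D\approx\log k/\log B$. Conditioning on a sum introduces an error of $B^{-\Omega(1)}$. This error must be smaller than the constant $e^{-O(D^2)}$ of Proposition~\ref{prop:enflo}. Balancing the two gives $\log B\approx(\log k)^{2/3}$.

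\end{document}
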